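\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Almost periodicity for the Benjamin--Ono equation]{Almost periodicity in time for the Benjamin--Ono equation with large quasi-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deift's conjecture for the Benjamin--Ono equation with smooth two-frequency data of arbitrary size. If the frequency vector is Diophantine, then the solution is global, bounded in every Sobolev space of the two-torus, and almost periodic in time. The Diophantine condition is necessary for this conclusion. The main step is to show that the Lax operator, which acts on an irrational half-plane of the lattice $\Z^2$, is uniformly localized at all energies and for every smooth potential. A product formula transfers this information to the solution.
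\end{abstract}
\maketitle

\section{introduction}

We study the long-time behavior of real solutions of the Benjamin--Ono equation
\begin{equation}\label{BO}
u_t+Hu_{xx}=\partial_x(u^2),\qquad u(0)=u_0,
\end{equation}
a model for long internal waves in deep water \cite{Ben}. The data are quasi-periodic with two frequencies. This means that they have the form $x\mapsto u_0(\omega x)$, where $u_0$ is a function on $\T^2=(\R/2\pi\Z)^2$ and $\omega\in\R^2$ has incommensurable entries. Following \cite{AA,Pap}, we pose \eqref{BO} on $\T^2$, with $\partial_x=\omega\cdot\nabla$ and with $H$ the Fourier multiplier with symbol $-i\operatorname{sgn}(\omega\cdot n)$.

The equation is completely integrable \cite{BK,Nak}, and G\'erard and Kappeler \cite{GK} proved that its spatially periodic solutions are almost periodic in time. Deift \cite{D1,D2} conjectured, originally for KdV, that almost periodicity in time persists for data that are only almost periodic in space. For \eqref{BO}, the conservation laws give no access to this question. They involve derivatives in the direction $\omega$ alone, and so do not control any Sobolev norm of positive order on $\T^2$; see \cite{AA,Pap}.

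We call $\omega$ \emph{Diophantine} if there are $c>0$ and $\tau\ge1$ with
\begin{equation}\label{dio}
|\omega\cdot n|\ge c|n|^{-\tau}\qquad\text{for all }n\in\Z^2\setminus\{0\}.
\end{equation}
This holds whenever $\omega_1/\omega_2$ is irrational and not a Liouville number. Our main result is the following.

\begin{theorem}\label{main}
Let $\omega\in\R^2$ be Diophantine and let $u_0\in C^\infty(\T^2)$ be real-valued. Then the solution of \eqref{BO} is global, and for every $k$ the map $t\mapsto u(t)$ is Bohr almost periodic from $\R$ to $H^k(\T^2)$. In particular, $\sup_t\|u(t)\|_{H^k(\T^2)}<\infty$, and $(t,x)\mapsto u(t,\omega x)$ is uniformly almost periodic on $\R^2$.
\end{theorem}

There is no smallness assumption and no spectral hypothesis. For example, the theorem applies to $A\cos x+B\cos\sqrt2x$ for all real $A$ and $B$. The arithmetic condition is sharp.

\begin{theorem}\label{sharp}
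Suppose that $\omega\in\R^2$ has incommensurable entries and is not Diophantine. Then there is a real $u_0\in C^\infty(\T^2)$ whose solution either is not global or is unbounded in some $H^k(\T^2)$.
\end{theorem}

Let us compare with earlier work. For two frequencies, Aitzhan and Ambrose \cite{AA} proved local wellposedness of \eqref{BO} in $H^s(\T^2)$ for $s>2$. Papenburg \cite{Pap}, whose paper is our starting point, combined a gauge transform with Strichartz estimates to treat small data on a unit time interval. He reached $s>15/8$ for almost every $\omega$, and Schippa \cite{Sch} lowered this threshold to $s>3/2$. See also \cite{Wang} on long-time wellposedness.

For KdV, almost periodicity in time is known for periodic data \cite{MT}, for certain rapidly approximable limit-periodic data \cite{Ego}, and for reflectionless data with sufficiently thick absolutely continuous spectrum \cite{BDGL,EVY}. The last class includes small analytic quasi-periodic data with Diophantine frequencies. There are similar results for the defocusing cubic Schr\"odinger equation \cite{FLLZ}. Both equations also admit counterexamples to the conjecture in its general form \cite{CKV,Zhang}. We know of no earlier proof of the conjecture, for any of these equations, that covers all smooth data with a given pair of incommensurable frequencies.

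The proof rests on the spectral theory of the Lax operator. Identify $L^2(\T^2)$ with $\ell^2(\Z^2)$ through the Fourier transform, and let $D$ and $Y$ be multiplication by $\omega\cdot n$ and by $n_2$. For $s\in\R$, let $P_s$ be the projection onto the half-plane
$\cH_s=\{n\in\Z^2:\omega\cdot n\ge s\}$. For a real function $u\in C^\infty(\T^2)$, put
\begin{equation}\label{Lax}
L_s=P_s(D-s-u)P_s\quad\text{on }\ell^2(\cH_s).
\end{equation}
At bounded energy, a state lies near the boundary line of $\cH_s$, and $Y$ measures its position along that line. Motion along the boundary corresponds to transfer to high frequencies transverse to $\omega$, which is what the conservation laws fail to see. We first show that this motion is slower than ballistic, in operator norm.

\begin{theorem}\label{ballistic}
If $\omega$ has incommensurable entries, then
$$\lim_{T\to\infty}\ \sup_{s}\ \frac1T\big\|e^{iTL_s}Ye^{-iTL_s}-Y\big\|=0.$$
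\end{theorem}

For Diophantine frequencies, this improves to uniform localization.

\begin{theorem}\label{local}
Let $\omega$ be Diophantine. For every $s$, the operator $L_s$ has simple eigenvalues $E_f$ and an orthonormal basis of eigenvectors $f$. These have centers $c_f\in\cH_s$ such that, for all $N$ and all $f\ne f'$ in the basis,
\begin{equation}\label{ULE}
|f(n)|\le C_N\la n-c_f\ra^{-N},\qquad |E_f-E_{f'}|\ge c\,\la c_f-c_{f'}\ra^{-\tau}.
\end{equation}
The constants $C_N$ and $c>0$ do not depend on $s$, $f$ or $f'$.
\end{theorem}

Along the boundary, the diagonal of $L_s$ is a sawtooth function sampled on the orbit of an irrational rotation. The closest relative of Theorem \ref{local} is therefore the work of Jitomirskaya and Kachkovskiy \cite{JK} on nearest-neighbor operators with monotone potentials. We take from them the idea that eigenvalue repulsion can give localization at every coupling. Their argument uses transfer matrices, and gives uniform localization where the Lyapunov exponent is bounded below. Long-range versions for small hopping were obtained in \cite{Cao,CSW}. Our operator has long-range hopping of arbitrary size and acts on a strip of infinite width, so we argue differently.

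Here is an outline. Replacing the slope of the boundary by a fraction $p/q$ gives a periodic operator. By an inequality from \cite{GK}, its band functions are separated by at least $1/q$ at every quasi-momentum. We deduce that the velocity is a sum of two commutators of controlled size (Lemma \ref{decomp}). Now suppose that Theorem \ref{ballistic} fails. Then states of maximal speed can be cut into wave packets that travel far without spreading. Each time such a packet crosses one period of an approximant, a certain bounded quadratic form increases by a fixed amount. If the boundary contains many consecutive periods, this is immediately absurd. Otherwise we use many scales at once, and obtain more well-separated packets than fit into a space of bounded dimension.

The separation of the bands also gives Theorem \ref{local}. By Ingham's inequality, times of order $q$ suffice to isolate a single eigenvector of the approximant, and in such times a state moves only $o(q)$. Finally, we extend G\'erard's explicit formula \cite{Ger} to the quasi-periodic setting. It expresses $\hat u(t,n)$ as an ordered product of the groups $e^{-itL_s}$ of the initial datum, taken as the boundary sweeps across the lattice. Localization controls this product uniformly in time.

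\begin{remark}
The proof uses that the boundary of $\cH_s$ is one-dimensional, and we make no claim for three or more frequencies. The bounds are not explicit, because Theorem \ref{ballistic} is proved by contradiction.
\end{remark}

\subsection{Organization of paper}
Section \ref{s:not} fixes notation, and Section \ref{s:pre} treats the periodic approximants. Theorems \ref{ballistic} and \ref{local} are proved in Sections \ref{s:bal} and \ref{s:loc}. Section \ref{s:apr} contains the product formula and the resulting a-priori bound. We complete the proof of Theorem \ref{main} in Section \ref{s:fin}, and prove Theorem \ref{sharp} in Section \ref{s:dio}.

\section{notation and basic properties}\label{s:not}

Unless stated otherwise, implicit constants depend only on $\omega$, on the function in \eqref{Lax}, and on parameters shown as subscripts. They never depend on $s$ or on an energy. By $O(R^{-\infty})$ we mean $O_N(R^{-N})$ for every $N$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm or the operator norm.

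If $u$ solves \eqref{BO} with frequency vector $\omega$, then $\mu u(\mu^2t)$ solves it with frequency vector $\mu\omega$, for any $\mu>0$. After this scaling and possibly a reflection of the torus, we may assume that
$$\omega=(1,\alpha),\qquad\alpha\notin\mathbb Q.$$
Points of $\Z^2$ are called \emph{sites}, and $\{n:n_2=j\}$ is \emph{column} $j$. We use the norm $|n|=\max(|\omega\cdot n|,|n_2|)$, and $\la n\ra=1+|n|$. Let $e_n(z)=e^{in\cdot z}$, and let $S_m$ be multiplication by $e_m$, which translates the lattice by $m$. A function $w$ acts as $\sum_m\hat w(m)S_m$. In operator identities, $(Dw)$ denotes multiplication by the function $Dw$. Operators on a subset of $\Z^2$ are extended by zero. We have
\begin{equation}\label{cov}
S_m^*L_sS_m=L_{s-\omega\cdot m},\qquad v:=i[L_s,Y]=P_s(\partial_{z_2}u)P_s.
\end{equation}

For a convergent $p/q$ of $\alpha$, we write $\delta=q\alpha-p$. We use the following standard facts, in which $q'$ is the next denominator \cite[Chapters X and XI]{HW}. One has $|\delta|<1/q'$, and of any two consecutive convergents at least one satisfies $q|\delta|<1/2$. Under \eqref{dio}, $q'\lesssim q^\tau$. If $\inf q|\delta|>0$, then $q'\lesssim q$, and there is a $C$ such that any $Cq$ consecutive multiples of $\alpha$ are $1/(10q)$-dense modulo one.

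We use Schur's test in the following form. Suppose that the rows and columns of a matrix are labelled by sites $n$ and $n'$, each site being used boundedly often. If the entries are both $O(R^{-\infty})$ and $O(\la n-n'\ra^{-\infty})$, then the norm is $O(R^{-\infty})$. We also need two known results.

\begin{proposition}[Ingham \cite{Ing}]\label{ingham}
If the real numbers $\lambda_j$ are separated by at least $\gamma>0$ and $(c_j)$ is a square-summable family in a Hilbert space, then
$$\sum_j\|c_j\|^2\lesssim\gamma\int_{|t|\le2\pi/\gamma}\Big\|\sum_je^{-it\lambda_j}c_j\Big\|^2dt.$$
\end{proposition}

\begin{proposition}\label{lwp}
Every real $u_0\in C^\infty(\T^2)$ gives a unique maximal smooth solution of \eqref{BO}. It conserves the mean and the $L^2$ norm, depends continuously on $u_0$ in $H^3(\T^2)$, and is global if its $H^3(\T^2)$ norm stays bounded.
\end{proposition}

The second proposition is the local theory of \cite{AA}, combined with the usual energy estimate $\frac d{dt}\|u\|_{H^k}\lesssim_k\|\nabla u\|_{L^\infty}\|u\|_{H^k}$.

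\section{preliminaries}\label{s:pre}

In Sections \ref{s:pre}--\ref{s:loc}, $u$ is a fixed smooth real function on $\T^2$.

\subsection{Rational slopes}
Let $\beta=p/q$ be in lowest terms and let $\sigma\in q^{-1}\Z$. Define $D^\beta$, $\cH^\beta_\sigma$, $P^\beta_\sigma$ and $L=L^\beta_\sigma$ as before, with $(1,\beta)$ in place of $\omega$. The operator $L$ commutes with $S_{(-p,q)}$. To $\psi\in\ell^2(\cH_\sigma^\beta)$ we associate
$$\Psi_k(y)=\sum_{n_1+\beta n_2=\sigma+k/q}\psi(n)e^{in_2y},\qquad k=0,1,2,\dots$$
Each sum runs over one orbit of the translation by $(-p,q)$. Hence $\Psi(y+2\pi/q)=\Theta\Psi(y)$ for a constant diagonal unitary $\Theta$. The map $\psi\mapsto\Psi$ is unitary onto the functions with this property, normed by $\frac1{2\pi}\int_0^{2\pi}\|\Psi\|^2dy$. It turns $Y$ into $-i\partial_y$, and $L$ into multiplication by the matrix
$$L(y)_{kk'}=\frac kq\,1_{k=k'}-\sum_{qm_1+pm_2=k-k'}\hat u(m)e^{im_2y}.$$
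Thus $v=-L'(y)$ and $L(y+2\pi/q)=\Theta L(y)\Theta^*$. The first assertion below is due to G\'erard and Kappeler \cite{GK}.

\begin{lemma}\label{gap}
The eigenvalues $\lambda_0(y)\le\lambda_1(y)\le\dots$ of $L(y)$ satisfy $\lambda_{j+1}(y)-\lambda_j(y)\ge1/q$. If $I$ is an interval and $\chi$ is the indicator of $q$ consecutive columns, then
$\|1_I(L)\chi\|_{HS}^2\le q|I|+1$.
\end{lemma}

\begin{proof}
The compression of $L(y)$ to $k\ge1$ is a copy of $L(y)+1/q$. So the first claim follows from the min-max principle. The $q$ columns meet each orbit exactly once. Therefore $\|1_I(L)\chi\|_{HS}^2$ is the average over $y$ of the number of eigenvalues in $I$.
\end{proof}

\begin{lemma}\label{decomp}
There are self-adjoint operators $B$ and $F$ on $\ell^2(\cH^\beta_\sigma)$ that commute with $S_{(-p,q)}$ and satisfy
$$v=i[L,B]+i[F,Y],\qquad\|B\|\lesssim q,\qquad\|F\|\lesssim q^{-1}.$$
\end{lemma}

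\begin{proof}
Let $\Pi_j(y)$ be the eigenprojections of $L(y)$, which are smooth in $y$ by Lemma \ref{gap}. We invert the commutator with $L(y)$ as in \cite{BDM}. Fix a real odd $g\in L^1(\R)$ with $\int g(t)e^{it\xi}dt=1/(i\xi)$ for $|\xi|\ge1$, and put
$$\Gamma X=q\int g(t)e^{iqtL(y)}Xe^{-iqtL(y)}dt.$$
Then $\|\Gamma X\|\lesssim q\|X\|$, and Lemma \ref{gap} gives $i[L(y),\Gamma X]=X-\sum_j\Pi_jX\Pi_j$. First order perturbation theory gives $\lambda_j'\Pi_j=\Pi_jL'\Pi_j$ and $\Pi_j'=[K,\Pi_j]$, where $K=-i\Gamma(L')$.

Each $\lambda_j$ has period $2\pi/q$, and $|\lambda_j'|\lesssim1$. Hence
$$F(y)=\sum_j(\lambda_j(y)-\lambda_j(0))\Pi_j(y)$$
has norm $O(1/q)$. Differentiating the partial sums and taking strong limits, we find
$$F'=\sum_j\Pi_jL'\Pi_j+[K,F].$$
It follows that $X:=v-i[F,Y]=F'-L'$ has norm $O(1)$, and that $\Pi_jX\Pi_j=0$ for all $j$. Take $B=\Gamma X$. Both $B(y)$ and $F(y)$ are conjugated by $\Theta$ when $y$ increases by $2\pi/q$, so they define operators of the required kind.
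\end{proof}

\subsection{Comparison with the irrational slope}
Now let $\beta=p/q$ be a convergent of $\alpha$. We call the intervals $(\sigma-1/q,\sigma]$ with $\sigma\in q^{-1}\Z$ \emph{cells}. Since $\omega\cdot n=n_1+\beta n_2+\delta n_2/q$, we have
\begin{equation}\label{match}
s-\delta j/q\in(\sigma-1/q,\sigma]\quad\Longrightarrow\quad\cH_s\text{ and }\cH^\beta_\sigma\text{ agree in column }j,
\end{equation}
and
\begin{equation}\label{W}
D-s=D^\beta-\sigma+W,\qquad W=\sigma-s+\delta Y/q.
\end{equation}

\begin{lemma}\label{cycle}
Let $q$ be a large convergent denominator, and let $s\in\R$ and $a\in\Z$. There are a set $\mathcal C\subset\Z^2$, which agrees with $\cH_s$ in the columns $|n_2-a|\le q/4$, and a self-adjoint operator $\cL$ on $\ell^2(\mathcal C)$ with the following properties. The off-diagonal part of $\cL$ has norm $O(1)$. Its spectrum consists of simple eigenvalues separated by at least $1/(2q)$. For $g\in\ell^2(\cH_s)$ supported in $|n_2-a|\le q/5$,
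$$\|(\cL-L_s)g\|=O(q^{-\infty})\|g\|.$$
\end{lemma}

\begin{proof}
On the window $|j-a|\le q/4$, the number $s-\delta j/q$ varies by less than $1/(2q)$. So it visits at most two adjacent cells. The two corresponding half-planes differ by a single orbit, which meets the window in at most one column. By \eqref{match}, one of them, say $\cH_\sigma^\beta$, agrees with $\cH_s$ on the whole window.

Let $\mathcal C$ be the part of $\cH^\beta_\sigma$ in $q$ consecutive columns centered at $a$. It contains one site of each orbit, so the matrix $L(0)$ acts on $\ell^2(\mathcal C)$. Its hopping is that of $u$, taken modulo $(-p,q)$. Let $\tilde W$ equal $W$ on the window, and the value of $W$ in column $a$ elsewhere. Put $\cL=L(0)+\tilde W$. The oscillation of $\tilde W$ is less than $1/(2q)$, so Lemma \ref{gap} and the min-max principle give the separation. Only coefficients $\hat u(m)$ with $|m_2|\ge q/20$ contribute to $(\cL-L_s)g$.
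\end{proof}

\begin{corollary}\label{repel}
Assume \eqref{dio}. There is $c>0$ such that, for all $s,E,a$ and $R\ge1$, there is no two-dimensional space of vectors $g\in\ell^2(\cH_s)$ supported in $|n_2-a|\le R$ on which $\|(L_s-E)g\|\le cR^{-\tau}\|g\|$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{cycle} with a large $q$ such that $5R\le q\lesssim R^\tau$. For small $c$, such a space would give two eigenvalues of $\cL$ within $1/(5q)$ of $E$.
\end{proof}

\section{absence of ballistic transport}\label{s:bal}

We prove Theorem \ref{ballistic}. The operator in that theorem is the averaged velocity
$$\bar v_T=\frac1T\int_0^Te^{itL_s}ve^{-itL_s}dt=\frac1T\big(e^{iTL_s}Ye^{-iTL_s}-Y\big).$$
The function $T\mapsto T\sup_s\max\operatorname{spec}(\bar v_T)$ is subadditive. Hence
$$v_*:=\lim_{T\to\infty}\sup_s\max\operatorname{spec}(\bar v_T)=\inf_{T>0}\sup_s\max\operatorname{spec}(\bar v_T)$$
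exists. The reflection $(z_2,\alpha)\mapsto(-z_2,-\alpha)$ reverses the sign of $v$, so it is enough to show that $v_*\le0$. For the rest of this section we assume that $v_*>0$, and we allow constants to depend on $v_*$.

\subsection{Wave packets of maximal speed}

\begin{lemma}\label{packet}
For every $\Lambda\ge1$ and all sufficiently large $\ell$, there are $s,E\in\R$ and a unit vector $\phi\in\ell^2(\cH_s)$ such that
$$\|(L_s-E)\phi\|\lesssim\ell^{-1},\qquad\|(Y-v_*t)e^{-itL_s}\phi\|\lesssim\ell\quad\text{for }0\le v_*t\le\Lambda\ell.$$
The implicit constants do not depend on $\Lambda$ or $\ell$.
\end{lemma}

\begin{proof}
Put $\kappa=\Lambda^{-2}$ and $t_1=\Lambda\ell/v_*$. Fix $T$ such that $\bar v_T\le v_*+\kappa^2$ for all $s$. We take $\ell$ large in terms of $T$ and $\Lambda$.

\emph{Step 1.} We find $s$, $E$ and a unit vector $\psi$ such that, with $L=L_s$,
\begin{equation}\label{joint}
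\|(L-E)\psi\|\le\ell^{-2},\qquad\|(\bar v_T-v_*)\psi\|\lesssim\kappa.
\end{equation}
Let $T'$ be a very large multiple of $T$. Choose $s$ and a unit vector $\psi_0$ with $\la\bar v_{T'}\psi_0,\psi_0\ra\ge v_*-\kappa^2/2$. Let $\chi_E=\ell\chi_0(\ell^2(L-E))$, where $\chi_0\in C_c^\infty(-1,1)$ is real and normalized in $L^2$. With the unitary Fourier transform on $\R$, we have $\int\chi_E^2\,dE=1$ and
$$\int\chi_E\bar v_{T'}\chi_E\,dE=\int|\hat\chi_0(t)|^2e^{-it\ell^2L}\bar v_{T'}e^{it\ell^2L}dt=\bar v_{T'}+O(\ell^2/T').$$
So for some $E$, the normalization $\psi_1$ of $\chi_E\psi_0$ satisfies $\la\bar v_{T'}\psi_1,\psi_1\ra\ge v_*-\kappa^2$. Now $\bar v_{T'}$ is an average of the operators $e^{ijTL}\bar v_Te^{-ijTL}$. Hence some $\psi=e^{-ijTL}\psi_1$ satisfies $\la\bar v_T\psi,\psi\ra\ge v_*-\kappa^2$. Since $0\le v_*+\kappa^2-\bar v_T\lesssim1$, this gives \eqref{joint}.

\emph{Step 2.} We show that for $|k|\le1/\ell$ and $0\le t\le t_1$,
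\begin{equation}\label{boost}
\|(L-E)e^{ikY}\psi\|\lesssim\ell^{-1},\qquad\|(\bar v_T-v_*)e^{-itL}e^{ikY}\psi\|\lesssim\Lambda^{-1}.
\end{equation}
We have $L^k:=e^{-ikY}Le^{ikY}=L+kv+O(k^2)$, which gives the first bound. For the second, note that
\begin{equation}\label{cob}
v+i[L,X]=\bar v_T,\qquad\text{where }X=\int_0^T(1-t/T)e^{itL}ve^{-itL}dt=O(T).
\end{equation}
Together with \eqref{joint}, this yields
$$(L^k-E-kv_*)(1+ikX)\psi=k(\bar v_T-v_*)\psi+O_T(\ell^{-2})=O(\kappa/\ell).$$
By Duhamel's formula, $e^{-itL^k}\psi=e^{-it(E+kv_*)}\psi+O(\Lambda\kappa)$ for $0\le t\le t_1$. Since $e^{-ikY}\bar v_Te^{ikY}=\bar v_T+O_T(k)$, the second bound in \eqref{boost} follows.

\emph{Step 3.} Let $\chi$ be a Schwartz function, normalized in $L^2$, with $\hat\chi$ supported in $[-1,1]$. For $a\in\R$, put $\psi_a=\ell^{-1/2}\chi((Y-a)/\ell)\psi$. Then $\int\|\psi_a\|^2da=1$. Plancherel's theorem in $a$ gives
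$$\int\|Z\psi_a\|^2da=\int|\hat\chi(k)|^2\|Ze^{ikY/\ell}\psi\|^2dk$$
for each of the operators $Z$ applied to $e^{ikY}\psi$ in \eqref{boost}. Therefore
$$\int\Big[\ell^{-2}\|(Y-a)\psi_a\|^2+\ell^2\|(L-E)\psi_a\|^2+\frac\Lambda\ell\int_0^{t_1}\|(\bar v_T-v_*)e^{-itL}\psi_a\|^2dt\Big]da\lesssim1.$$
Choose $a$ with $\psi_a\ne0$ for which the bracket is $O(\|\psi_a\|^2)$, and let $\phi=\psi_a/\|\psi_a\|$. By \eqref{cob} and Cauchy--Schwarz, for $0\le t\le t_1$,
$$\|(Y-a-v_*t)e^{-itL}\phi\|\le\|(Y-a)\phi\|+2\|X\|+\int_0^{t_1}\|(\bar v_T-v_*)e^{-it'L}\phi\|\,dt'\lesssim\ell.$$
A lattice translation and \eqref{cov} reduce to the case $|a|\le1$.
\end{proof}

We now view the packet from its own position. For an integer $0\le a\le\Lambda\ell$, let $m(a)$ be the site in column $a$ for which $s_a:=s-\omega\cdot m(a)$ lies in $(0,1]$. Thus $s_a\equiv s-a\alpha$ modulo one. Put
$$\phi_a=S_{m(a)}^*e^{-i(a/v_*)L_s}\phi\in\ell^2(\cH_{s_a}).$$
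The triple $(s_a,E,\phi_a)$ satisfies the bounds of Lemma \ref{packet} for $0\le v_*t\le\Lambda\ell-a$.

\subsection{Crossing one period}
Let $\beta=p/q$ be a convergent with $q|\delta|<1/2$ and $q\ge\ell$. Let $I=(\sigma-1/q,\sigma]\subset(0,1]$ be a cell. Its \emph{core} is
$$I^\circ=\{s':s'-\delta j/q\in I\text{ for all }j\in[-q/8,9q/8]\}.$$
This is a subinterval of $I$ of length at least $3/(8q)$. With $B$ the operator given by Lemma \ref{decomp} for $L^\beta_\sigma$, put $b_I(\psi)=q^{-1}\la B\psi,\psi\ra$. There is a constant $C_1$ such that, for all unit vectors,
\begin{equation}\label{C1}
|b_I(\psi)|\le C_1,\qquad|b_I(\psi)-b_I(\psi')|\le C_1\|\psi-\psi'\|.
\end{equation}

Fix a smooth function $\zeta_0$ supported in $[-1/8,9/8]$ and equal to one on $[-1/16,17/16]$, and write $\zeta=\zeta_0(Y/q)$. If $s_a\in I^\circ$, then \eqref{match} and \eqref{W} give
\begin{equation}\label{cut}
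\zeta L_{s_a}\psi=(L^\beta_\sigma+W)\zeta\psi+P^\beta_\sigma[u,\zeta]\psi,\qquad\psi\in\ell^2(\cH_{s_a}),
\end{equation}
where $0\le W<1/q$ on the support of $\zeta$.

\begin{lemma}\label{period}
If $s_a\in I^\circ$ and $a+q\le\Lambda\ell$, then $s_{a+q}\in I$ and
$$b_I(\phi_{a+q})-b_I(\phi_a)=1+O(\ell/q).$$
\end{lemma}

\begin{proof}
Since $s_a-\delta\in I$, we have $s_{a+q}=s_a-\delta$ and $m(a+q)-m(a)=(-p,q)$. Let $\psi(t)=e^{-itL_{s_a}}\phi_a$ for $0\le v_*t\le q$. Then $\psi(q/v_*)=S_{(-p,q)}\phi_{a+q}$.

The cutoff is constant near $v_*t$, so $|1-\zeta_0(j/q)|\lesssim|j-v_*t|/q$ and
$$|\zeta_0(j/q)-\zeta_0((j+m_2)/q)|\lesssim q^{-2}|m_2|\,(|j-v_*t|+|m_2|).$$
With $\tilde\psi=\zeta\psi$, it follows that $\|\psi-\tilde\psi\|\lesssim\ell/q$ and $\|[u,\zeta]\psi\|\lesssim\ell/q^2$. Moreover, $W=w(t)+\delta q^{-1}(Y-v_*t)$ for a real scalar $w(t)$. So \eqref{cut} gives
$$i\partial_t\tilde\psi=(L^\beta_\sigma+w(t))\tilde\psi+O(\ell/q^2).$$
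Both $Y\tilde\psi$ and $B\tilde\psi$ have norm $O(q)$. By Lemma \ref{decomp},
$$\frac d{dt}\la(Y-B)\tilde\psi,\tilde\psi\ra=\la i[F,Y-v_*t]\tilde\psi,\tilde\psi\ra+O(\ell/q)=O(\ell/q).$$
Hence $\la(Y-B)\tilde\psi,\tilde\psi\ra$ changes by $O(\ell)$ over the whole time interval. But $\la Y\tilde\psi,\tilde\psi\ra=v_*t+O(\ell)$ increases by $q+O(\ell)$. So $\la B\psi,\psi\ra$ also increases by $q+O(\ell)$. Since $B$ commutes with $S_{(-p,q)}$, this is the claim.
\end{proof}

\begin{lemma}\label{compact}
Suppose that $M\ge1$ and $M\ell\le q\le CM\ell$. Then all the vectors $\phi_a$ with $s_a\in I^\circ$ lie within distance $O(1/M)$ of one subspace of dimension $O_C(M^4)$.
\end{lemma}

\begin{proof}
By \eqref{cut}, $\|(L^\beta_\sigma-E)\zeta\phi_a\|\lesssim1/\ell$. Let $\Pi$ be the spectral projection of $L^\beta_\sigma$ onto $[E-M/\ell,E+M/\ell]$. Then $\|\phi_a-\Pi\zeta\phi_a\|\lesssim1/M$. By Lemma \ref{gap}, $\|\Pi\zeta\|_{HS}^2\lesssim_CM^2$. So only $O_C(M^4)$ singular values of $\Pi\zeta$ exceed $1/M$.
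\end{proof}

\subsection{Proof of Theorem \ref{ballistic}}
Fix $M$ so large that the error in Lemma \ref{period} is at most $1/2$ whenever $q\ge M\ell$, and that the distance in Lemma \ref{compact} is less than $1/(8C_1)$. This choice does not depend on $\Lambda$ or $\ell$.

\emph{Case 1: $\inf q|\delta|=0$.} Fix an integer $K>4C_1$, and put $\Lambda=(2K+10)M$. Take a large convergent denominator with $(2K+10)q|\delta|<1$, and let $\ell=q/M$. As $j$ runs through $[0,\Lambda\ell]$, the number $s-\delta j/q$ moves by less than $1/q$. So it changes cell at most once. Hence there is an integer $a$ such that it stays in one cell for $j\in[a-q,a+(K+1)q]\subset[0,\Lambda\ell]$.

Since $s_a\equiv s-\delta a/q$ modulo $q^{-1}\Z$, the points $s_a,s_{a+q},\dots,s_{a+(K-1)q}$ lie in the core of a single cell $I$. Lemma \ref{period} gives $b_I(\phi_{a+Kq})-b_I(\phi_a)\ge K/2>2C_1$. This contradicts \eqref{C1}.

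\emph{Case 2: $\inf q|\delta|>0$.} There is a constant $C$ such that, for every $\ell\ge1$, we can choose convergent denominators $q_1<q_2<\dots$, each with $q|\delta|<1/2$, such that
$$M\ell\le q_1\le CM\ell,\qquad8q_i\le q_{i+1}\le Cq_i.$$
Choose cells $I_i\subset(0,1]$ of length $1/q_i$ with $I_{i+1}\subset I_i^\circ$. By Lemma \ref{compact}, there is an $N$, independent of $\Lambda$ and $\ell$, such that any $1/(2C_1)$-separated subset of $\{\phi_a:s_a\in I_1^\circ\}$ has fewer than $N$ elements.

Let $Q=q_{N+1}$, so that $Q\lesssim_N\ell$. By the density property in Section \ref{s:not}, we may fix $\Lambda$, independently of $\ell$, so large that each of the sets
$$\mathcal A_i=\{a\in\Z:0\le a\le\Lambda\ell-iQ,\ s_a\in I_i^\circ\},\qquad1\le i\le N+1,$$
is nonempty. Then take $\ell$ large enough for Lemma \ref{packet}. Let $a_i^*$ maximize $b_{I_i}(\phi_a)$ over $\mathcal A_i$, and put $a_i=a_i^*+q_i$.

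If $i<i'$, then $s_{a_{i'}}\in I_{i'}\subset I_i^\circ$ and $a_{i'}\le\Lambda\ell-iQ$. So $a_{i'}\in\mathcal A_i$, and Lemma \ref{period} gives
$$b_{I_i}(\phi_{a_i})\ge b_{I_i}(\phi_{a_i^*})+\tfrac12\ge b_{I_i}(\phi_{a_{i'}})+\tfrac12.$$
By \eqref{C1}, the $N$ vectors $\phi_{a_2},\dots,\phi_{a_{N+1}}$ are $1/(2C_1)$-separated. They all have $s_{a_i}\in I_1^\circ$, which contradicts the choice of $N$. \qed

\section{uniform localization}\label{s:loc}

From now until the end of Section \ref{s:fin} we assume \eqref{dio}, except in Proposition \ref{product}. We begin by turning Theorem \ref{ballistic} into a bound on tails.

\begin{lemma}\label{cone}
For $n\in\cH_s$ and $|t|\le4\pi q$, we have $\|1_{|Y-n_2|>q/6}\,e^{-itL_s}e_n\|=O(q^{-\infty})$.
\end{lemma}

\begin{proof}
Put $\epsilon=10^{-3}$, and fix $T$ with $\|\bar v_{\pm T}\|\le\epsilon$ for all $s$. Let $\tilde L$ be obtained from $L_s$ by deleting the coefficients $\hat u(m)$ with $|m_2|>\sqrt q$. This changes the propagator by $O(q^{-\infty})$ for $|t|\le4\pi q$. For $\eta=\pm q^{-1/2}$,
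$$\tilde L^\eta:=e^{\eta Y}\tilde Le^{-\eta Y}=L_s+i\eta v+O(\eta^2).$$
Duhamel's formula gives
$$e^{\mp iT\tilde L^\eta}=e^{\mp iTL_s}(1\pm\eta T\bar v_{\pm T})+O_T(\eta^2).$$
For large $q$, this has norm at most $1+2\epsilon|\eta|T$. Iterating, we get $\|e^{-it\tilde L^\eta}\|\lesssim e^{2\epsilon|\eta t|}$. Using both signs of $\eta$, we find that the tail for $\tilde L$ is $O(e^{(8\pi\epsilon-1/6)\sqrt q})$.
\end{proof}

\begin{proposition}\label{corr}
Uniformly over Borel functions $\varphi$ with $|\varphi|\le1$,
$$\la\varphi(L_s)e_n,e_{n'}\ra=O(\la n-n'\ra^{-\infty}).$$
\end{proposition}

\begin{proof}
Put $E_n=\omega\cdot n-s$. Iterated commutators of $D$ with $u$ are bounded, so $\|(L_s-E_n)^ke_n\|\lesssim_k1$. The spectral measure of $e_n$ therefore decays rapidly away from $E_n$. This gives rapid decay in $|\omega\cdot(n-n')|$. It remains to prove rapid decay in $R=|n_2-n_2'|$.

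Let $q$ be the largest convergent denominator not exceeding $R$, so that $q\gtrsim R^{1/\tau}$. Apply Lemma \ref{cycle} with $a=n_2$. Write $\chi=1_{|Y-a|\le q/5}$ and $\chi_{\rm far}=1_{|Y-a|>q/6}$. The commutators $[\chi,L_s]$ and $[\chi,\cL]$ are bounded, and they are $O(q^{-\infty})$ on vectors supported in $|n_2-a|\le q/6$. By Lemmas \ref{cycle} and \ref{cone}, the function $\chi e^{-itL_s}e_n$ solves $i\partial_tg=\cL g$ up to an error $O(q^{-\infty})$. Hence
$$\|\chi_{\rm far}e^{-it\cL}e_n\|=O(q^{-\infty})\qquad\text{for }|t|\le4\pi q.$$
Let $h$ run over an orthonormal eigenbasis of $\cL$, with eigenvalues $\lambda_h$. Proposition \ref{ingham}, with $\gamma=1/(2q)$, gives
\begin{equation}\label{ing}
\sum_h|h(n)|^2\,\|\chi_{\rm far}h\|^2=O(q^{-\infty}).
\end{equation}

Fix $K>2\tau^2$, and allow constants to depend on $K$. Call $h$ \emph{significant} if $|h(n)|\ge q^{-K}$. There are at most $q^{2K}$ significant eigenvectors. By \eqref{ing} and Lemma \ref{cycle}, each of them satisfies
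\begin{equation}\label{quasi}
\|h-\chi h\|+\|(L_s-\lambda_h)\chi h\|=O(q^{-\infty}).
\end{equation}
The remaining eigenvectors contribute $O(q^{-K})$ to $\sum_h|h(n)|^2$. Indeed, only $O(q^{1+K/2})$ eigenvalues lie within $q^{K/2}$ of $E_n$, and the others are controlled by $\|(\cL-E_n)e_n\|\lesssim1$.

Let $\Sigma_n$ be the $q^{-K}$-neighborhood of the significant eigenvalues. Expanding $e_n$ in the $h$'s and using \eqref{quasi}, we obtain
$$\|1_{\R\setminus\Sigma_n}(L_s)e_n\|\lesssim q^{-K/2}.$$
Define $\Sigma_{n'}$ in the same way. A point $E\in\Sigma_n\cap\Sigma_{n'}$ would give two disjointly supported unit vectors, both within $2R$ of column $n_2$, with $\|(L_s-E)g\|\lesssim q^{-K}\lesssim R^{-K/\tau}$. For large $R$, Corollary \ref{repel} forbids this. So the two sets are disjoint, and $|\la\varphi(L_s)e_n,e_{n'}\ra|\lesssim R^{-K/(2\tau)}$. Since $K$ is arbitrary, the proof is complete.
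\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{corr}, each orbit $\{e^{-itL_s}e_n:t\in\R\}$ is precompact. Hence $L_s$ has pure point spectrum. Each eigenspace is spanned by the rapidly decaying vectors $1_{\{E\}}(L_s)e_n$. If two of these were independent, their truncations to $|n_2|\le R$ would contradict Corollary \ref{repel} for large $R$. So the eigenvalues are simple.

For a normalized eigenvector $f$, let $c_f$ be a point where $|f|$ is largest. Proposition \ref{corr} with $\varphi=1_{\{E_f\}}$ gives
$$|f(n)|^2\le|f(n)f(c_f)|=O(\la n-c_f\ra^{-\infty}).$$
For the second bound in \eqref{ULE}, truncate $f$ and $f'$ to the columns within $R=C\la c_f-c_{f'}\ra$ of $c_f$, with $C$ large. On the span of the truncations, $\|(L_s-E_f)g\|\le(|E_f-E_{f'}|+O(R^{-\infty}))\|g\|$. Now apply Corollary \ref{repel}.
\end{proof}

It follows from \eqref{ULE} that $E_f=\omega\cdot c_f-s+O(1)$ and $|f(c_f)|\gtrsim1$. Since $\sum_f|f(n)|^2\le1$, each site is the center of only $O(1)$ eigenvectors. Thus Schur's test applies to matrices written in these bases. We also need to follow an eigenvector as the boundary moves.

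\begin{lemma}\label{follow}
Let $s<s'$, and let $f$ be a normalized eigenvector of $L_s$. If all sites of $\cH_s\setminus\cH_{s'}$ are at distance at least $\varrho\ge1$ from $c_f$, then $L_{s'}$ has a normalized eigenvector $f'$ with $\|f-f'\|=O(\varrho^{-\infty})$.
\end{lemma}

\begin{proof}
With $E=E_f-(s'-s)$, we have
$$(L_{s'}-E)P_{s'}f=P_{s'}u(P_s-P_{s'})f=O(\varrho^{-\infty}).$$
Expand $P_{s'}f$ in the eigenbasis of $L_{s'}$. The eigenvectors centered farther than $\varrho$ from $c_f$ contribute $O(\varrho^{-\infty})$. By \eqref{ULE}, all but at most one of the others have eigenvalues at distance $\gtrsim\varrho^{-\tau}$ from $E$. These also contribute $O(\varrho^{-\infty})$. The remaining one, multiplied by a suitable phase, is $f'$.
\end{proof}

\section{a-priori bound}\label{s:apr}

Now let $u(t)$ be the maximal smooth solution of \eqref{BO}. We write $L_s(t)$ for the operator \eqref{Lax} with potential $u(t)$, and $L_s=L_s(0)$. The results of Section \ref{s:loc} are applied only to $u_0$.

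\subsection{A product formula}
The next proposition is the quasi-periodic form of G\'erard's formula \cite{Ger}. It holds for every irrational $\alpha$.

\begin{proposition}\label{product}
There are unitary operators $U(t)$ on $\ell^2(\cH_0)$ such that
$$L_0(t)=U(t)L_0U(t)^*,\qquad P_0u(t)=U(t)P_0u_0.$$
For a site $n$ with $\xi=\omega\cdot n\ge0$ and an integer $J\ge1$, put $h=\xi/J$, $s_j=jh$ and
$$V_J(t)=\big(e^{-it(2hL_{s_J}+h^2)}P_{s_J}\big)\cdots\big(e^{-it(2hL_{s_1}+h^2)}P_{s_1}\big).$$
Then $\la U(t)\psi,e_n\ra=\lim_{J\to\infty}\la V_J(t)\psi,e_n\ra$ for all $\psi\in\ell^2(\cH_0)$.
\end{proposition}

\begin{proof}
For a function $w$, write $T_w=P_swP_s$, and let $A_s=-i(T_{|D|u}-T_u^2)$. We have $P_s(|D|u)(1-P_s)=P_s(Du)(1-P_s)$ and $(1-P_s)(|D|u)P_s=-(1-P_s)(Du)P_s$. These identities imply
$$[T_{|D|u},T_u]=T_{Du}T_u+T_uT_{Du}-T_{D(u^2)}.$$
Since $[D,T_w]=T_{Dw}$ and $u_t=-iD|D|u+iD(u^2)$, we obtain the Lax equation $\partial_tL_s(t)=[A_s,L_s(t)]$.

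The operator $A_s$ is bounded and skew-adjoint, and its iterated commutators with $D$ and $Y$ are bounded. Let $\tilde U_s(t)$ be its propagator, and put $U_s(t)=\tilde U_s(t)e^{-itL_s^2}$. Then $L_s(t)=U_s(t)L_sU_s(t)^*$ and $\partial_tU_s=G_sU_s$, where
$$G_s=A_s-iL_s(t)^2=-iP_s\big[(D-s)^2-2u(D-s)+(|D|u-Du)\big]P_s.$$
The function $|D|u-Du$ has only frequencies with $\omega\cdot m<0$. This has two consequences.

First, if $\omega\cdot n=s$, then $G_se_n=0$, and so $U_s(t)e_n=e_n$. Set $U=U_0$. Since $P_0u(t)=-L_0(t)e_0$, we get $P_0u(t)=U(t)P_0u_0$.

Second, if $s'=s+h$ and $Q=P_s-P_{s'}$, then
$$P_{s'}G_s=\big(G_{s'}-i(2hL_{s'}(t)+h^2)\big)P_{s'}+2iP_{s'}u(D-s)Q.$$
The operator in parentheses generates $U_{s'}(t)e^{-it(2hL_{s'}+h^2)}$, and $\|(D-s)Q\|\le h$. By Duhamel's formula,
\begin{equation}\label{step}
\big\|P_{s'}U_s(t)\psi-U_{s'}(t)e^{-it(2hL_{s'}+h^2)}P_{s'}\psi\big\|\le2h\Big|\int_0^t\|u(t')\|_{L^\infty}\|QU_s(t')\psi\|\,dt'\Big|.
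\end{equation}

By density, it suffices to prove the limit formula for $\psi=e_m$. In the rest of this proof, constants may depend on $m$, $\xi$ and $t$. Let $\psi_j$ be the result of applying the first $j$ factors of $V_J(t)$ to $\psi$. The commutators $[Y,L_s]$ and $[D,L_s]$ are bounded, so $\|Y\psi_j\|+\|D\psi_j\|\lesssim1$. Also, $[Y,L_s^2]$ is bounded relative to $L_s$. It follows that $\|YU_{s_j}(t')\psi_j\|\lesssim1$ for $t'$ between $0$ and $t$.

Given $R\ge1$, only $O(R)$ of the strips $\cH_{s_j}\setminus\cH_{s_{j+1}}$ contain a site with $|n_2|\le R$. For each of the other strips, the right side of \eqref{step}, applied to $\psi_j$, is $O(h/R)$. Summing over $j$ gives
$$\|P_\xi U(t)\psi-U_\xi(t)V_J(t)\psi\|\lesssim R^{-1}+R/J.$$
Take $R=\sqrt J$, pair with $e_n$, and use $U_\xi(t)e_n=e_n$.
\end{proof}

\subsection{Estimates uniform in time}
The time $t$ enters $V_J(t)$ only through functions of the operators $L_s$. So we look for cutoffs that commute with them exactly. Fix a site $n_0$ and a radius $r$. Let $\Omega=\{n:|n-n_0|\le r\}$ and $d(n)=\big||n-n_0|-r\big|$, and put
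$$Z_s=\sum_fw_f\la\,\cdot\,,f\ra f,\qquad w_f=\|1_\Omega f\|^2,$$
where $f$ runs over the eigenbasis of $L_s$.

\begin{lemma}\label{barrier}
The following bounds are uniform in $n_0$ and $r$.
\begin{enumerate}
\item $\|Z_s1_{|n-n_0|\ge r+R}\|+\|(P_s-Z_s)1_{|n-n_0|\le r-R}\|=O(R^{-\infty})$.
\item If $s<s'$ and $d\ge\varrho\ge1$ on $\cH_s\setminus\cH_{s'}$, then $\|Z_{s'}P_{s'}-P_{s'}Z_s\|=O(\varrho^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that $|n-n_0|\ge r+R$. Then $c_f$ is at distance at least $R/2$ from $n$ or from $\Omega$. So $w_f|f(n)|=O(R^{-\infty})$, and Schur's test applies. The second term is treated in the same way, with $1-w_f$ in place of $w_f$.

For (2), the matrix entries in the two eigenbases are $(w_{f'}-w_f)\la f,f'\ra$. They decay rapidly in $|c_f-c_{f'}|$. So it is enough to show that they are $O(\varrho^{-\infty})$ when $|c_f-c_{f'}|<\varrho/4$. If $d(c_f)\ge\varrho/2$, then $w_f$ and $w_{f'}$ are within $O(\varrho^{-\infty})$ of the same number, $0$ or $1$. Otherwise, Lemma \ref{follow} provides an eigenvector $f''$ of $L_{s'}$ with $\|f-f''\|=O(\varrho^{-\infty})$. If $f'$ is a multiple of $f''$, then $w_{f'}-w_f=O(\varrho^{-\infty})$. If it is not, then $\la f,f'\ra=\la f-f'',f'\ra=O(\varrho^{-\infty})$.
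\end{proof}

\begin{proposition}\label{decay}
Let $0=s_0<s_1<\dots<s_J\le\xi$, let $|\varphi_j|\le1$, and put
$$V=\varphi_J(L_{s_J})P_{s_J}\cdots\varphi_1(L_{s_1})P_{s_1}.$$
If $m,n\in\cH_0$ and $\min(\omega\cdot m,\omega\cdot n)\le\xi$, then
$$|\la Ve_m,e_n\ra|\lesssim_N(1+\xi)^{(\tau+2)N}\la m-n\ra^{-N}.$$
The constant does not depend on $J$, on the $s_j$, or on the $\varphi_j$.
\end{proposition}

\begin{proof}
Let $n_0\in\{m,n\}$ satisfy $\omega\cdot n_0\le\xi$, and let $\chi_r$ be the indicator of the ball of radius $r$ about $n_0$. Take $R\ge1+\xi$. We may insert further levels with $\varphi_j=1$. In this way we write $V$ as a product of $O(R^{\tau+1})$ blocks, in each of which the level rises by at most $cR^{-\tau}$.

Consider one block $V'$, running from level $s$ to level $s'$, and put $\mathcal D=\cH_s\setminus\cH_{s'}$. For small $c$, \eqref{dio} shows that distinct sites of $\mathcal D$ lie in columns more than $20R$ apart. Also $|\omega\cdot(n'-n_0)|<R$ for $n'\in\mathcal D$. Hence, for any $\rho\ge R$, at most two of the distances $|n'-n_0|$, $n'\in\mathcal D$, lie in $[\rho,\rho+12R]$. We can therefore choose $r\in[\rho+R,\rho+11R]$ such that $d\ge R$ on $\mathcal D$. The separation also gives $\sum_{n'\in\mathcal D}d(n')^{-N}\lesssim_NR^{-N}$ for $N\ge2$.

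Each $Z_{s_j}$ commutes with $\varphi_j(L_{s_j})$, and different steps remove disjoint sets of sites. Summing Lemma \ref{barrier}(2) over the steps of the block, we get $\|Z_{s'}V'-V'Z_s\|=O(R^{-\infty})$. Together with Lemma \ref{barrier}(1), this yields
$$\|(1-\chi_{\rho+12R})V'\chi_\rho\|+\|\chi_\rho V'(1-\chi_{\rho+12R})\|=O(R^{-\infty}).$$
All blocks are contractions, so iteration gives
$$\|(1-\chi_{CR^{\tau+2}})V\chi_R\|+\|\chi_RV(1-\chi_{CR^{\tau+2}})\|=O(R^{-\infty}).$$
If $|m-n|$ exceeds a large multiple of $(1+\xi)^{\tau+2}$, take $R$ to be a small multiple of $|m-n|^{1/(\tau+2)}$. Otherwise the claim follows from $\|V\|\le1$.
\end{proof}

\subsection{Sobolev bounds}

\begin{proposition}\label{apriori}
For every $k$, we have $\|u(t)\|_{H^k(\T^2)}\lesssim_k1$ uniformly on the interval of existence.
\end{proposition}

\begin{proof}
Propositions \ref{product} and \ref{decay} show that, for $\xi=\omega\cdot n\ge0$,
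\begin{equation}\label{Udecay}
|\la U(t)e_m,e_n\ra|\lesssim_N(1+\xi)^{(\tau+2)N}\la m-n\ra^{-N}.
\end{equation}
Hence $|\hat u(t,n)|\lesssim_N(1+\xi)^{(\tau+2)N}\la n\ra^{-N}$. It now suffices to show that $\|\partial_x^ku(t)\|\lesssim_k1$ for every $k$. Indeed, this gives $|\hat u(t,n)|\lesssim_k(1+\xi)^{-k}$, and the geometric mean of the two bounds decays rapidly in $n$.

Throughout the proof, $\phi$ denotes a vector supported in $0\le\omega\cdot n\le1$. By \eqref{Udecay} and Schur's test, $\|\la D\ra^kU(t)^*\phi\|\lesssim_k\|\phi\|$. Therefore
\begin{equation}\label{strip}
\|L_0(t)^k\phi\|=\|L_0^kU(t)^*\phi\|\lesssim_k\|\phi\|.
\end{equation}
For a function $w$, put $\|w\|_*=\sup_{\|\phi\|=1}\|w\phi\|$. Taking $\phi=e_0$ gives $\|w\|\le\|w\|_*$. The strips $j\le\omega\cdot n\le j+1$ are lattice translates of one another, so Cauchy--Schwarz gives
\begin{equation}\label{rel}
\|wg\|\lesssim\|w\|_*\|\la D\ra^{3/4}g\|.
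\end{equation}
If $w$ is real, then $\|w\|_*\le2\sup_{\|\phi\|=1}\|P_0(w\phi)\|$. To see this, apply the map $g\mapsto e_{(1,0)}\bar g$ to $(1-P_0)(w\phi)$. This map preserves the class of vectors $\phi$, and it sends frequencies $\omega\cdot n<0$ to frequencies $\omega\cdot n>1$.

We prove by induction on $k$ that, uniformly in $t$,
\begin{equation}\label{ind}
\|\partial_x^ju(t)\|_*\lesssim1\quad(j<k),\qquad\|\la D\ra^kg\|\lesssim\sum_{j\le k}\|L_0(t)^jg\|\quad(g=P_0g).
\end{equation}
The case $k=0$ is trivial. Assume \eqref{ind}, and apply it to $g=L_0(t)\phi=D\phi-P_0(u\phi)$. By \eqref{strip}, $\|D^kP_0(u\phi)\|\lesssim\|\phi\|$. The Leibniz rule then gives $\|P_0((\partial_x^ku)\phi)\|\lesssim\|\phi\|$, and hence $\|\partial_x^ku\|_*\lesssim1$. Next, the Leibniz rule, \eqref{rel} and \eqref{ind} give
$$\|D^{k+1}g\|\le\|D^kL_0(t)g\|+\|D^k(ug)\|\lesssim\sum_{j\le k+1}\|L_0(t)^jg\|+\|\la D\ra^{k+3/4}g\|.$$
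The last term is absorbed by interpolation. This proves \eqref{ind} for $k+1$.
\end{proof}

\section{finishing the proof: almost periodicity in time}\label{s:fin}

By Propositions \ref{lwp} and \ref{apriori}, the solution is global and bounded in every $H^k(\T^2)$. It remains to prove the following.

\begin{lemma}\label{ap}
For $m,n\in\cH_0$, the function $t\mapsto\la U(t)e_m,e_n\ra$ is Bohr almost periodic.
\end{lemma}

\begin{proof}
Constants may depend on $m$ and $n$, but not on $t$ or $J$. The case $n=0$ is trivial, so assume that $\xi=\omega\cdot n>0$. Let $R$ be large. Call the $j$th factor of $V_J(t)$ \emph{exceptional} if $\cH_{s_{j-1}}\setminus\cH_{s_j}$ contains a site of norm at most $R$. We split $V_J(t)$ into $O(R^2)$ blocks, each of which is either one exceptional factor or a maximal run of other factors.

Let $\Pi_s$ be the projection onto the $O(R^2)$ eigenvectors of $L_s$ with $|c_f|\le R/2$. By Proposition \ref{decay}, every partial product of $V_J(t)$ maps $e_m$ to a vector that decays rapidly, uniformly in $t$ and $J$. So if we replace each block $V'(t)$ by $V'(t)\Pi_s$, where $s$ is its initial level, then $V_J(t)e_m$ changes by $O(R^{-\infty})$. Let $f$ be an eigenvector in the range of $\Pi_s$.

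If the block is an exceptional factor ending at level $s'$, then
$$V'(t)f=\sum_{|c_{f'}|\le R}e^{-it(2hE_{f'}+h^2)}\la f,f'\ra f'+O(R^{-\infty}),$$
where $f'$ runs over eigenvectors of $L_{s'}$.

If the block is a run, we construct eigenvectors $f_0=f,f_1,f_2,\dots$ at its successive levels. Let $\varrho_i>R$ be the least norm of a site removed in the $i$th step of the run. Suppose that $\|f_{i-1}-f\|\le1/2$. Then the center of $f_{i-1}$ is within $O(1)$ of $c_f$, and so it is at distance at least $\varrho_i/3$ from the sites removed. Lemma \ref{follow} provides $f_i$ with $\|f_i-f_{i-1}\|=O(\varrho_i^{-\infty})$. Since
$$\sum_i\varrho_i^{-N}\le\sum_{|n'|>R}|n'|^{-N}\lesssim_N R^{2-N}\qquad(N\ge3),$$
the construction continues to the end of the run. Adding up the errors gives
$$V'(t)f=e^{-it\nu}f+O(R^{-\infty}),\qquad\nu=\sum_{i\ge1}(2hE_{f_i}+h^2)=O(R).$$

In both cases, $V'(t)\Pi_s$ is within $O(R^{-\infty})$ of an operator-valued trigonometric polynomial, uniformly in $t$. Multiplying the $O(R^2)$ blocks, we obtain scalar trigonometric polynomials $p_J$ with
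$$\sup_t|\la V_J(t)e_m,e_n\ra-p_J(t)|\lesssim R^{-1}.$$
The number of terms of $p_J$, its coefficients and its frequencies are all bounded in terms of $R$, independently of $J$. Hence a subsequence of the $p_J$ converges pointwise to a trigonometric polynomial $p$. By Proposition \ref{product}, $\sup_t|\la U(t)e_m,e_n\ra-p(t)|\lesssim R^{-1}$. Since $R$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\in\cH_0$, the series
$$\hat u(t,n)=\sum_{m\in\cH_0}\hat u_0(m)\la U(t)e_m,e_n\ra$$
converges uniformly in $t$. So $\hat u(\cdot,n)$ is almost periodic by Lemma \ref{ap}. The remaining coefficients are the complex conjugates of these. By Proposition \ref{apriori}, the Fourier series of $u(t)$ converges in every $H^k(\T^2)$, uniformly in $t$. Thus $u$ is a uniform limit of $H^k(\T^2)$-valued trigonometric polynomials in $t$. Taking $k=2$ and restricting to the line $z=\omega x$ gives the last assertion.
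\end{proof}

\section{Diophantine conditions}\label{s:dio}

We prove Theorem \ref{sharp}. The mechanism is that a Fourier mode with very small $\omega\cdot m$ acts as a Galilean boost whose speed varies across the torus.

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that every smooth real datum $g$ gives a global solution $\Phi_tg$ that is bounded in every $H^k(\T^2)$. The sets $\{g:\sup_t\|\Phi_tg\|_{H^3}\le M\}$ are closed in $C^\infty(\T^2;\R)$. By Baire's theorem, one of them contains a nonempty open set $\mathcal O$. Fix a nonconstant $u_0\in\mathcal O$, and let $u(t)=\Phi_tu_0$.

There is a $k\ge1$ such that $u_0+\theta\in\mathcal O$ for all large $m\in\Z^2$, where
$$\theta(z)=a\cos(m\cdot z),\qquad a=|m|^{-k}.$$
Since $\omega$ is not Diophantine, we can let $m\to\infty$ along a sequence with $\varepsilon:=|\omega\cdot m|\le a^3$. With $\mathcal J_j$ denoting the Bessel functions, put
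$$w(t,z)=\theta(z)+u(t,z+2t\theta(z)\omega)=\theta(z)+\sum_{n,j}i^j\mathcal J_j(2ta\,\omega\cdot n)\,\hat u(t,n)\,e_{n+jm}(z).$$

If $\theta$ were constant, $w$ would solve \eqref{BO}. For $0\le t\le1/a$, we claim that
\begin{equation}\label{res}
\|w_t+Hw_{xx}-\partial_x(w^2)\|_{L^\infty}\lesssim\varepsilon.
\end{equation}
In the nonlinear term, the errors contain $\partial_x\theta$ or $t\partial_x\theta$, and both are $O(\varepsilon)$. In the linear term, replacing $n$ by $n+jm$ changes the symbol of $H\partial_x^2$ by $O(\varepsilon|j|(|\omega\cdot n|+|j|))$. Moreover, $\sum_j(1+j^2)|\mathcal J_j(y)|\lesssim(1+|y|)^3$, and $u(t)$ is bounded in every Sobolev space. This proves \eqref{res}.

The products $V_J(t)$ in Proposition \ref{product} for two data $g$ and $g'$ differ in norm by at most $2|t|\xi\|g-g'\|_{L^\infty}$. So for $\xi=\omega\cdot n'>0$,
$$|\widehat{\Phi_tg}(n')-\widehat{\Phi_tg'}(n')|\le(1+2|t|\xi\|g\|)\,\|g-g'\|_{L^\infty}.$$
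Together with \eqref{res}, this shows that the function $t'\mapsto\widehat{\Phi_{t-t'}w(t')}(n')$ has Lipschitz constant $O((1+t\xi)\varepsilon)$ on $[0,t]$. Hence, for bounded $\xi$ and $0\le t\le1/a$,
\begin{equation}\label{shadow}
\big|\widehat{\Phi_t(u_0+\theta)}(n')-\hat w(t,n')\big|\lesssim\varepsilon a^{-2}\le a.
\end{equation}

The mean and the $L^2$ norm of $u$ are conserved, and $u(t)$ is bounded in $H^3$. So there is a finite set $\mathcal F$ of sites with $\omega\cdot n>0$ such that $\max_{n\in\mathcal F}|\hat u(t,n)|\gtrsim1$ for all $t$. Fix $\gamma\in(0,1)$ such that $\mathcal J_1(2\gamma\,\omega\cdot n)\ne0$ for all $n\in\mathcal F$, and take $t=\gamma/a$. For $n\in\mathcal F$,
$$\hat w(t,n+m)=i\mathcal J_1(2\gamma\,\omega\cdot n)\,\hat u(t,n)+o(1)\qquad\text{as }m\to\infty,$$
because all other terms involve $\hat u(t,\cdot)$ at sites of norm $\gtrsim|m|$. By \eqref{shadow}, $\|\Phi_t(u_0+\theta)\|_{H^3}\gtrsim|m|^3$. This contradicts $u_0+\theta\in\mathcal O$.
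\end{proof}

\end{document}
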